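\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{nr}[theorem]{}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\V}{\textup{V}}
\newcommand{\C}{\textup{C}}
\newcommand{\N}{\textup{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\cD}{\mathcal{D}}
\numberwithin{equation}{section}

\title{On Higman's subgroup problem and metanilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16S34, 16U60, 20C05, 20C11}
\keywords{integral group ring, finite groups of units, supersolvable groups, isomorphism problem, permutation lattices}

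\begin{document}

\begin{abstract}
We address Higman's question whether every finite group of normalized units of the integral group ring $\ZZ G$ is isomorphic to a subgroup of the finite group $G$. We answer it affirmatively for nilpotent-by-abelian groups, hence for supersolvable groups, and for abelian-by-nilpotent groups.

Both results are cases of one theorem, which applies whenever the nilpotent residual of $G'$ is central in the nilpotent residual of $G$. The embedding we construct respects all normal subgroups of $G$.

For solvable groups having $p$-length at most one for every prime $p$, the answer is known to be negative in general. We prove that a finite group of normalized units is then still a subdirect product of sections of $G$.
\end{abstract}

\maketitle

\section{Introduction}

For a finite group $G$ we write $\V(\ZZ G)$ for the group of units of augmentation $1$ in the integral group ring $\ZZ G$. The following question goes back to the thesis of G.~Higman \cite{Hig} (see \cite{MdR} for a survey).

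\vskip1em

\textbf{Higman's subgroup problem (Sub).} Is every finite subgroup of $\V(\ZZ G)$ isomorphic to a subgroup of $G$?

\vskip1em

If the answer is yes, we say that $G$ satisfies (Sub). Applied to group bases, (Sub) implies that $\ZZ G$ determines $G$ up to isomorphism. So (Sub) fails for M.~Hertweck's counterexample to the isomorphism problem \cite{Her01}, which is a metanilpotent group.

Nilpotent groups satisfy (Sub) by a theorem of A.~Weiss \cite{Wei91}, and metabelian groups do so by a theorem of Z.~Marciniak and S.K.~Sehgal \cite{MS}. For larger classes there are results on special kinds of subgroups. Group bases are isomorphic to $G$ if $G$ is abelian-by-nilpotent \cite{RS} or nilpotent-by-abelian \cite{Kim}. Subgroups of prime power order embed into $G$ if $G$ is metanilpotent \cite{DJ}, and cyclic subgroups embed if $G$ is solvable \cite{Her08}. To the best of our knowledge, (Sub) itself has been open for supersolvable groups and for abelian-by-nilpotent groups. It cannot be obtained for these classes from rational conjugacy, since the Zassenhaus conjectures fail for metabelian groups \cite{Her02,EM}.

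\vskip1em

We settle (Sub) for a class which contains both. Let $\gamma_\infty(G)$ denote the nilpotent residual of $G$, that is, the last term of its lower central series. In Section~\ref{sec:meta} we prove that $G$ satisfies (Sub) provided
\begin{equation}\label{hyp}
[\gamma_\infty(G'),\gamma_\infty(G)]=1
\end{equation}
(Theorem~\ref{main}). This covers all nilpotent-by-abelian groups, all abelian-by-nilpotent groups and all direct products of such groups (Corollary~\ref{cor:classes}). Thus the two results on group bases quoted above extend to arbitrary finite subgroups of units.

The main work is done in Section~\ref{sec:sylow}, for groups with a normal Sylow subgroup. There we also obtain a substitute for (Sub) which holds for all metanilpotent groups and all Sylow tower groups: every finite subgroup of $\V(\ZZ G)$ is a subdirect product of sections of $G$ (Theorem~\ref{sections}).

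\vskip1em

Several of our tools are well established. Applying Weiss' criterion for permutation lattices to the double action module is due to Weiss \cite{Wei88}, and Hertweck used it for single units of Sylow-by-abelian groups \cite{Her06}. The decomposition in Lemma~\ref{key} is an elementary form of the Brauer construction \cite{Bro}. Writing $G$ as a subdirect product, with one factor for each prime, was used for group bases in \cite{KR} and for single units in \cite[Section~3]{BKS}. The additional step here is Proposition~\ref{extend}. It corrects an embedding of the normal Sylow subgroup so that it fits \emph{any} embedding of the complement with the right character values. This freedom allows us to glue the embeddings found at the different primes.

\section{Preliminaries and the Double Action}\label{sec:prelim}

All groups called $G$, $U$, $P$ or $K$ are finite. We write $\ZZ_p$ for the $p$-adic integers and $\varepsilon$ for the augmentation of a group ring. For a finite nilpotent group $X$, its Sylow $p$-subgroup and its Hall $p'$-subgroup are $X_p$ and $X_{p'}$. If $U\le \V(\ZZ G)$ and $L$ is a normal subgroup of $G$, we put
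$$U(L)=\{u\in U \;:\; u \text{ maps to $1$ in } \ZZ[G/L]\}.$$

The first two of the following statements are classical \cite[Corollary~1.5, Lemma~37.3]{Seh}, and the third is the main result of \cite{Wei91}.

\begin{nr}\label{facts}
Let $U$ be a finite subgroup of $\V(\ZZ G)$.
\begin{enumerate}
\item\label{BH} If $1\ne u\in U$, then the coefficient of $1$ in $u$ is zero (Berman--Higman).
\item\label{order} $|U|$ divides $|G|$.
\item\label{nilp} If $G$ is nilpotent, then $U$ is conjugate by a unit of $\QQ G$ to a subgroup of $G$.
\end{enumerate}
\end{nr}

We also need Weiss' criterion \cite[Theorem~2]{Wei88}.

\begin{theorem}\label{weiss}
Let $\Pi$ be a finite $p$-group, $\Pi_0$ a normal subgroup of $\Pi$ and $M$ a $\ZZ_p\Pi$-lattice. Suppose that $M$ is free over $\ZZ_p\Pi_0$ and that the fixed points $M^{\Pi_0}$ form a permutation lattice for $\Pi/\Pi_0$. Then $M$ has a $\ZZ_p$-basis which is permuted by $\Pi$.
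\end{theorem}

The next lemma is well known.

\begin{lemma}\label{kernel}
Let $U\le\V(\ZZ G)$ be finite and let $L$ be a solvable normal subgroup of $G$. Then every prime divisor of $|U(L)|$ divides $|L|$.
\end{lemma}

\begin{proof}
By induction along a chief series of $G$ through $L$ we may suppose that $L$ is a $p$-group. Then the kernel of $\FF_pG\to\FF_p[G/L]$ is nilpotent. So for $u\in U(L)$ and large $n$ we have $u^{p^n}\equiv 1 \bmod p\ZZ G$, and $u^{p^n}=1$ by \ref{facts}.\eqref{BH}.
\end{proof}

For homomorphisms $\alpha,\beta\colon U\to\V(\ZZ G)$ we write $\alpha\approx\beta$ if $\chi(\alpha(u))=\chi(\beta(u))$ for all $u\in U$ and all $\chi\in\Irr(G)$. This holds if $\alpha$ and $\beta$ are conjugate by a unit of $\QQ G$ or of $\ZZ_pG$. The relation is preserved on passing to a quotient of $G$, and it implies $\ker\alpha=\ker\beta$. If $\alpha$ and $\beta$ take values in $G$, it means that $\alpha(u)$ and $\beta(u)$ are conjugate in $G$ for each $u$.

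The \emph{double action module} ${}_\alpha\ZZ_pG$ is $\ZZ_pG$ with $U\times G$ acting by
$$(u,g)\cdot m=\alpha(u)\,m\,g^{-1}.$$
Its character is $(u,g)\mapsto\sum_{\chi\in\Irr(G)}\chi(\alpha(u))\chi(g^{-1})$. The value at $(u,1)$ is $|G|$ times the coefficient of $1$ in $\alpha(u)$. Lattices over $\ZZ_p$ for a finite $p'$-group are projective and are determined by their characters. Hence
\begin{equation}\label{same}
{}_\alpha\ZZ_pG\cong{}_\beta\ZZ_pG\qquad\text{if $\alpha\approx\beta$ and $p\nmid|U\times G|$.}
\end{equation}

Finally we recall the basic facts on coprime action \cite[Chapter~4]{Isa}. If a $p'$-group $K$ acts on a $p$-group $P$, then
\begin{equation}\label{coprime}
P=[P,K]\,\C_P(K),\qquad [P,K,K]=[P,K],
\end{equation}
and if $P$ is abelian, then $[P,K]\cap\C_P(K)=1$.

\section{Groups with a Normal Sylow Subgroup}\label{sec:sylow}

Except in Theorem~\ref{sections}, we use the following notation in this section. Let $G=P\rtimes K$, where $P$ is a $p$-group and $K$ is a $p'$-group, and identify $G/P$ with $K$. Let $U$ be a finite subgroup of $\V(\ZZ G)$ and set $Q=U(P)$. Then $Q$ is a $p$-group by Lemma~\ref{kernel}, and $U/Q$ is a $p'$-group by \ref{facts}.\eqref{order}. By the Schur--Zassenhaus Theorem we can write
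$$U=Q\rtimes C .$$
The natural map $\alpha\colon C\to\V(\ZZ K)$ is injective.

\begin{lemma}\label{key}
There are a homomorphism $\theta\colon Q\to P$ and a subgroup $S$ of $C\times K$ with the following properties.
\begin{itemize}
\item[a)] There is $x\in\ZZ_pG$ with $\varepsilon(x)\in\ZZ_p^\times$ and $ux=x\,\theta(u)$ for all $u\in Q$.
\item[b)] $\theta^{-1}(L)=U(L)$ for every normal subgroup $L$ of $G$ contained in $P$. In particular $\theta$ is injective.
\item[c)] $\theta(cuc^{-1})=k\,\theta(u)\,k^{-1}$ for all $u\in Q$ and $(c,k)\in S$.
\item[d)] The permutation lattice $\ZZ_p[(C\times K)/S]$ is isomorphic to a direct summand of ${}_\alpha\ZZ_pK$, and $S$ projects onto $C$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $M=\ZZ_pG$ be the double action module of $\Gamma=U\times G$. The group $\Pi=Q\times P$ is a normal Sylow $p$-subgroup of $\Gamma$, with complement $C\times K$. The lattice $M$ is free for $1\times P$, and its fixed points under $1\times P$ form a copy of $\ZZ_pK$ on which $\Pi$ acts trivially. By Theorem~\ref{weiss}, $M$ has a basis $X$ which is permuted by $\Pi$.

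The non-trivial elements of $1\times P$ have trace zero on $M$, so $1\times P$ acts freely on $X$. The natural map $M\to\ZZ_pK$ is the passage to coinvariants under $1\times P$. It therefore induces a bijection from the set of $(1\times P)$-orbits on $X$ to a basis of $\ZZ_pK$. As $\Pi$ acts trivially on $\ZZ_pK$, every $\Pi$-orbit on $X$ is a single $(1\times P)$-orbit. Thus the stabilizer $D_x$ of $x\in X$ in $\Pi$ is a complement to $1\times P$ in $\Pi$. In other words,
$$D_x=\{(u,\theta_x(u))\;:\;u\in Q\}$$
for a homomorphism $\theta_x\colon Q\to P$.

Let $\cD$ be a $\Pi$-conjugacy class of complements to $1\times P$ in $\Pi$. Denote by $W_\cD$ the subspace of $\FF_pK$ spanned by the images of those $x\in X$ for which $D_x\in\cD$. Then
$$\FF_pK=\bigoplus_{\cD}W_\cD .$$
We claim that $W_\cD$ is the image of $M^D$ in $\FF_pK$, for any $D\in\cD$. Indeed, $M^D$ is spanned by the sums over the $D$-orbits on $X$. All members of such an orbit have the same image in $\FF_pK$, so an orbit of length greater than one contributes zero. An element $x\in X$ is fixed by $D$ exactly when $D_x=D$, since both groups have order $|Q|$. Moreover, each $x$ with $D_x\in\cD$ has a $\Pi$-translate with stabilizer $D$, and this translate has the same image as $x$. This proves the claim.

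The group $C\times K$ permutes the classes $\cD$ by conjugation. Since $\gamma M^D=M^{\gamma D\gamma^{-1}}$, the claim shows that $\gamma W_\cD=W_{\gamma\cD\gamma^{-1}}$ for $\gamma\in C\times K$. Fix a class $\cD$ with $\varepsilon(W_\cD)\ne0$, and let $S$ be its stabilizer in $C\times K$.

Define a linear map $\FF_pK\to\FF_p[(C\times K)/S]$ by $w\mapsto\varepsilon(w)\,\gamma S$ for $w\in\gamma W_\cD$, and by zero on the summands outside the orbit of $W_\cD$. As $\varepsilon$ is invariant, this is an epimorphism of $(C\times K)$-modules. Since $C\times K$ is a $p'$-group, it lifts to a split epimorphism
$${}_\alpha\ZZ_pK\longrightarrow\ZZ_p[(C\times K)/S].$$
The fixed points of $1\times K$ on the left have rank one. Hence $1\times K$ is transitive on $(C\times K)/S$, which means that $S$ projects onto $C$. This proves d).

For $D\in\cD$ we have $\Pi S=\Pi\,\N_{\Pi S}(D)$. By the Schur--Zassenhaus Theorem, $\N_{\Pi S}(D)$ contains a $\Pi$-conjugate of $S$. So we can choose $D\in\cD$ normalized by $S$. By the proof of the claim there is $x\in X$ with $D_x=D$ and $\varepsilon(x)\in\ZZ_p^\times$. Put $\theta=\theta_x$. Then a) says that $D$ fixes $x$, and c) says that $S$ normalizes $D$.

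To prove b), note that $U(L)\le Q$. The $(1\times L)$-orbits on $X$ correspond bijectively to a basis of $\ZZ_p[G/L]$ which is permuted by $\Pi$. For $u\in Q$ we have $(u,1)x=(1,\theta(u)^{-1})x$. Hence $(u,1)$ fixes the image of $x$ in this basis if and only if $\theta(u)\in L$. If $u\in U(L)$, then $(u,1)$ fixes the whole basis. If $u\notin U(L)$, then $(u,1)$ has trace zero on $\ZZ_p[G/L]$ by \ref{facts}.\eqref{BH}, so it fixes no basis element.
\end{proof}

We draw a first consequence. A solvable group $G$ has $p$-length at most one if $G/\OO_{p'}(G)$ has a normal Sylow $p$-subgroup. Metanilpotent groups, Sylow tower groups and solvable groups with abelian Sylow subgroups have this property for all primes \cite[VI, \S6]{Hup}.

\begin{theorem}\label{sections}
Let $G$ be a finite solvable group which has $p$-length at most one for every prime $p$. Then every finite subgroup $U$ of $\V(\ZZ G)$ is a subdirect product of sections of $G$. In particular $U$ satisfies every law of $G$.
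\end{theorem}

\begin{proof}
The hypothesis passes to quotients, and we use induction on $|G|$. The groups $U(\OO_{p'}(G))$, for $p$ dividing $|G|$, intersect trivially by Lemma~\ref{kernel} and \ref{facts}.\eqref{order}. So $U$ is a subdirect product of its images in the groups $\V(\ZZ[G/\OO_{p'}(G)])$. We may therefore assume that $G=P\rtimes K$ and $U=Q\rtimes C$ are as above, with $P\neq1$.

The subgroup $C_0=\C_C(Q)$ is normal in $U$ and meets $Q$ trivially. Hence $U$ is a subdirect product of $U/Q$ and $U/C_0$. The first group is a subdirect product of sections of $K$, by induction. For the second, take $\theta$ and $S$ as in Lemma~\ref{key}, and let $T$ be the projection of $S$ to $K$. By c) and d), $T$ normalizes $\theta(Q)$, and $\theta$ identifies the group of automorphisms induced by $C$ on $Q$ with the one induced by $T$ on $\theta(Q)$. Consequently
$$U/C_0\cong\theta(Q)T/\C_T(\theta(Q)),$$
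which is a section of $G$.
\end{proof}

To embed all of $U$ into $G$, we would like $S$ to contain the graph of a given embedding of $C$ into $K$. Lemma~\ref{key} only provides a statement on permutation modules. Under the following hypothesis this is enough, once $\theta$ is changed suitably.

\begin{proposition}\label{extend}
Assume that $[P,K']$ is centralized by $[P,K]$. Let $\theta$ be as in Lemma~\ref{key}, and let $\psi\colon C\to K$ be any homomorphism with $\psi\approx\alpha$. Then $\psi$ extends to an injective homomorphism $\varphi\colon U\to G$ such that
\begin{itemize}
\item[a)] $\varphi(u)\in[P,K']\,\theta(u)$ for all $u\in Q$,
\item[b)] $\varphi^{-1}(L)=U(L)$ for every normal subgroup $L$ of $G$ contained in $P$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $S$ be as in Lemma~\ref{key}. By \eqref{same}, the lattice $Y=\ZZ_p[(C\times K)/S]$ is a direct summand of ${}_\psi\ZZ_pK$. We use this fact twice.

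First, let $S^+=S\,(1\times K')$. Then $\ZZ_p[(C\times K)/S^+]$ is a quotient of ${}_\psi\ZZ_pK$ on which $1\times K'$ acts trivially. So it is a quotient of $\ZZ_p[K/K']$, on which every $(c,\psi(c))$ acts trivially. It follows that $(c,\psi(c))\in S^+$. That is,
\begin{equation}\label{abelianpart}
\text{for every $c\in C$ there is $k\in\psi(c)K'$ with $(c,k)\in S$.}
\end{equation}

Second, let $K_0=\{k\in K:(1,k)\in S\}$ and $e=|K_0|^{-1}\sum_{k\in K_0}k\in\ZZ_pK$. Let $w\in\ZZ_pK$ be the image of the coset $S$ under a split embedding of $Y$ into ${}_\psi\ZZ_pK$. Since $w$ is fixed by $S$, we have
\begin{equation}\label{intertwine}
wk=\psi(c)\,w\qquad\text{for all }(c,k)\in S.
\end{equation}
Regard $Y$ as a right $\ZZ_pK$-module through the action of $1\times K$. As $S$ projects onto $C$, this module is isomorphic to $e\ZZ_pK$, with the coset $S$ corresponding to $e$. So the splitting is a homomorphism of right modules $\ZZ_pK\to e\ZZ_pK$ which sends $w$ to $e$. If $w'$ denotes the image of $1$, then
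\begin{equation}\label{leftinverse}
w'w=e .
\end{equation}

Now put $A=[P,K']$ and $B=\C_P(K')$. The group $A$ is normal in $G$, and $B$ is normalized by $K$. As $A\le[P,K]$, the hypothesis implies that $A$ is abelian. By \eqref{coprime} we have $A=[A,K']$, so $A\cap B=1$ and $P=A\rtimes B$. Conjugation makes $A$ a left $\ZZ_pG$-module. We denote this action by a dot and write $A$ additively when convenient. Since $[P,K]$ centralizes $A$, the actions of $P$ and of $\ZZ_pK$ on $A$ commute.

For $u\in Q$ write $\theta(u)=a(u)b(u)$ with $a(u)\in A$ and $b(u)\in B$. Then $b$ is a homomorphism and
$$a(uv)=a(u)+b(u)\cdot a(v)\qquad(u,v\in Q).$$
By Lemma~\ref{key}~c), for $(c,k)\in S$ we have
\begin{equation}\label{components}
a(cuc^{-1})=k\cdot a(u),\qquad b(cuc^{-1})=k\,b(u)\,k^{-1}.
\end{equation}
Taking $c=1$ gives $a(u)=e\cdot a(u)$. Define
$$\theta'\colon Q\to P,\qquad \theta'(u)=\bigl(w\cdot a(u)\bigr)\,b(u).$$
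This is a homomorphism, because the action of $w$ on $A$ commutes with that of $B$.

Let $c\in C$ and choose $k$ as in \eqref{abelianpart}. As $K'$ centralizes $B$, the elements $k$ and $\psi(c)$ act on $B$ in the same way. Together with \eqref{intertwine} and \eqref{components} this yields
$$\theta'(cuc^{-1})=\bigl(wk\cdot a(u)\bigr)\,k\,b(u)\,k^{-1}
=\bigl(\psi(c)w\cdot a(u)\bigr)\,\psi(c)\,b(u)\,\psi(c)^{-1}
=\psi(c)\,\theta'(u)\,\psi(c)^{-1}.$$
Therefore $\varphi(uc)=\theta'(u)\psi(c)$ defines a homomorphism $U\to G$. It extends $\psi$ and satisfies a).

Let $L\le P$ be normal in $G$. The map $\psi$ is injective, since $\psi\approx\alpha$. So $\varphi^{-1}(L)=\theta'^{-1}(L)$. By \eqref{coprime}, applied to the action of $K'$ on $L$, we have $L=(L\cap A)(L\cap B)$. Thus a product $ab$ with $a\in A$ and $b\in B$ lies in $L$ if and only if both factors do. Furthermore $L\cap A$ is a $\ZZ_pK$-submodule of $A$, and $a(u)=w'w\cdot a(u)$ by \eqref{leftinverse}. Hence $w\cdot a(u)\in L$ if and only if $a(u)\in L$. We conclude that $\theta'^{-1}(L)=\theta^{-1}(L)=U(L)$. This is b), and the case $L=1$ shows that $\varphi$ is injective.
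\end{proof}

\begin{remark}
No assumption on the structure of $K$ was made in Proposition~\ref{extend}. For example, suppose that $P$ is abelian and that every finite subgroup of $\V(\ZZ K)$ is conjugate in $\QQ K$ to a subgroup of $K$. Then a suitable $\psi$ always exists, and $P\rtimes K$ satisfies (Sub).
\end{remark}

\section{Metanilpotent Groups}\label{sec:meta}

Condition \eqref{hyp} is inherited by subgroups, quotients and direct products. It forces $G$ to be metanilpotent. Indeed, $\gamma_\infty(G')\le\gamma_\infty(G)\le G'$, so $\gamma_\infty(G)/\gamma_\infty(G')$ is nilpotent, and \eqref{hyp} says that $\gamma_\infty(G')$ is central in $\gamma_\infty(G)$.

\begin{theorem}\label{main}
Let $G$ be a finite group with $[\gamma_\infty(G'),\gamma_\infty(G)]=1$, and let $U$ be a finite subgroup of $\V(\ZZ G)$. Then there is an injective homomorphism $\varphi\colon U\to G$ such that $\varphi^{-1}(L)=U(L)$ for every normal subgroup $L$ of $G$.
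\end{theorem}

\begin{proof}
Put $N=\gamma_\infty(G)$ and $\bar G=G/N$. Both groups are nilpotent. In what follows $p$ runs over the prime divisors of $|G|$, and $G^{(p)}=G/N_{p'}$. The natural map
\begin{equation}\label{pullback}
G\longrightarrow\Bigl\{(g_p)\in\prod_pG^{(p)}\;:\;\text{all $g_p$ have the same image in }\bar G\Bigr\}
\end{equation}
is an isomorphism, for it is injective and both sides have order $|\bar G|\prod_p|N_p|$.

Fix $p$ for the moment. The preimage $P$ of $\bar G_p$ is a normal Sylow $p$-subgroup of $G^{(p)}$. Write $G^{(p)}=P\rtimes K$. Then $K$ maps isomorphically onto $\bar G_{p'}$, and $[P,K]$ maps to $1$ in $\bar G$. By \eqref{coprime},
$$[P,K]\le\gamma_\infty\bigl(G^{(p)}\bigr)\qquad\text{and}\qquad[P,K']\le\gamma_\infty\bigl((G^{(p)})'\bigr).$$
So $G^{(p)}$ satisfies the hypothesis of Proposition~\ref{extend}. Let $U^{(p)}=Q\rtimes C$ be the image of $U$ in $\V(\ZZ G^{(p)})$, decomposed as in Section~\ref{sec:sylow}. Choose $\theta$, $S$ and $x$ as in Lemma~\ref{key}. These choices are made once for each $p$ and are kept for the rest of the proof.

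We first construct a homomorphism $U\to\bar G$. By Lemma~\ref{key}~c) and d), the composite of $\theta$ with $P\to\bar G_p$ is invariant under conjugation by $C$. So it extends to a homomorphism $U^{(p)}\to\bar G_p$ which is trivial on $C$. Let $\tau_p\colon U\to\bar G_p$ be the resulting map, and let $\alpha_p\colon U\to\V(\ZZ\bar G_p)$ be induced by the projection of $G$ onto $\bar G_p$. Then $\alpha_p$ also factors through $U^{(p)}$, and it is trivial on $C$ by \ref{facts}.\eqref{order}. The image $\bar x$ of $x$ in the local ring $\ZZ_p\bar G_p$ is a unit. By Lemma~\ref{key}~a) we have $\alpha_p(u)\bar x=\bar x\,\tau_p(u)$ for all $u\in U$. Hence $\tau_p\approx\alpha_p$. Put
$$\tau=(\tau_p)_p\colon U\longrightarrow\prod_p\bar G_p=\bar G .$$

We claim that $\tau\approx\bar\alpha$, where $\bar\alpha\colon U\to\V(\ZZ\bar G)$ is the natural map. By \ref{facts}.\eqref{nilp} there is a homomorphism $\lambda=(\lambda_p)_p\colon U\to\bar G$ with $\lambda\approx\bar\alpha$. Projecting to $\bar G_p$ we find $\lambda_p\approx\alpha_p\approx\tau_p$. Thus $\lambda_p(u)$ and $\tau_p(u)$ are conjugate in $\bar G_p$, for all $u$ and all $p$. So $\lambda(u)$ and $\tau(u)$ are conjugate in $\bar G$, and the claim follows.

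Next we lift $\tau$ to each $G^{(p)}$. Fix $p$ again and identify $\bar G_{p'}$ with $K$. By the claim, the $p'$-component $U\to K$ of $\tau$ has the same character values as the natural map $U\to\V(\ZZ K)$, and hence the same kernel. It therefore factors through $U^{(p)}/Q\cong C$, and it defines a homomorphism $\psi\colon C\to K$ to which Proposition~\ref{extend} applies. Composing the embedding given there with $U\to U^{(p)}$, we obtain
$$\varphi_p\colon U\to G^{(p)}.$$
The composite of $\varphi_p$ with $G^{(p)}\to\bar G$ equals $\tau$. To see this, view both maps on $U^{(p)}$. They agree on $Q$ by Proposition~\ref{extend}~a), and they agree on $C$ by the choice of $\psi$. By \eqref{pullback}, the maps $\varphi_p$ combine to a homomorphism $\varphi\colon U\to G$.

It remains to compare the subgroups $\varphi^{-1}(L)$ and $U(L)$ for a normal subgroup $L$ of $G$. By \ref{facts}.\eqref{order} it suffices to show that they contain the same $p$-elements, for each $p$ dividing $|G|$. Let $u\in U$ be a $p$-element. Put $L_1=LN_{p'}$, and let $L_0$ be the preimage in $G$ of $(L_1/N_{p'})\cap P$. Then $L_1/L$ and $L_1/L_0$ are solvable $p'$-groups. Consequently
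$$\varphi(u)\in L\iff\varphi(u)\in L_1\iff\varphi(u)\in L_0,$$
and Lemma~\ref{kernel}, applied to $G/L$ and to $G/L_0$, gives
$$u\in U(L)\iff u\in U(L_1)\iff u\in U(L_0).$$
The two conditions on the right are equivalent by Proposition~\ref{extend}~b), applied to the normal subgroup $L_0/N_{p'}$ of $G^{(p)}$. So $\varphi^{-1}(L)=U(L)$. For $L=1$ this shows that $\varphi$ is injective.
\end{proof}

\begin{corollary}\label{cor:classes}
The following finite groups satisfy (Sub):
\begin{itemize}
\item[a)] nilpotent-by-abelian groups, and in particular supersolvable groups;
\item[b)] abelian-by-nilpotent groups;
\item[c)] all sections of direct products of groups as in a) and b).
\end{itemize}
\end{corollary}

\begin{proof}
In a) we have $\gamma_\infty(G')=1$, and the commutator subgroup of a supersolvable group is nilpotent \cite[VI, \S9]{Hup}. In b) the group $\gamma_\infty(G)$ is abelian and contains $\gamma_\infty(G')$. So \eqref{hyp} holds in both cases, and hence also in c). Now apply Theorem~\ref{main}.
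\end{proof}

\begin{corollary}\label{cor:iso}
Let $G$ be a finite group with $[\gamma_\infty(G'),\gamma_\infty(G)]=1$. If $\ZZ H\cong\ZZ G$ for a group $H$, then $H\cong G$.
\end{corollary}

\begin{proof}
After multiplying its elements by signs, the image of $H$ in $\ZZ G$ becomes a subgroup of $\V(\ZZ G)$ which is isomorphic to $H$ and has order $|G|$. By Theorem~\ref{main} it embeds into $G$.
\end{proof}

\begin{remark}
\begin{itemize}
\item[a)] Corollary~\ref{cor:iso} contains the results of \cite{RS} and \cite{Kim} on group bases which were quoted in the introduction. The class defined by \eqref{hyp} is larger than the union of the two classes treated there. For instance, it contains $\SL(2,3)\times(C_3^2\rtimes Q_8)$, where $Q_8$ acts faithfully.
\item[b)] Condition \eqref{hyp} cannot be weakened to $G$ being metanilpotent. Hertweck's group of order $2^{21}\cdot97^{28}$ has a normal Sylow $97$-subgroup, and its integral group ring has a group basis not isomorphic to it \cite{Her01}. The same example shows that the conclusion of Theorem~\ref{sections} cannot be strengthened to (Sub).
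\item[c)] In general the embedding in Theorem~\ref{main} cannot be induced by conjugation with a unit of $\QQ G$. By \cite{EM} this already fails for a cyclic group $U$ and a metabelian group $G$.
\end{itemize}
\end{remark}

\end{document}
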